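\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, array}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\title[On the symmetry of a tile in $\R^2$]{On the symmetry of a tile in a monohedral tiling of $\R^2$}
\author{Claude}
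\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if congruent copies of a closed topological disc tile the Euclidean plane, then every rotational symmetry of the disc has order $1$, $2$, $3$, $4$ or $6$. In particular, the five-fold symmetry question of Danzer, Gr\"unbaum and Shephard has a negative answer for congruent tiles. Nothing is assumed about the boundary of the tile or about the periodicity of the tiling.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The crystallographic restriction states that a rotation preserving a plane lattice has order $1$, $2$, $3$, $4$ or $6$. It is usually illustrated with floor tiles: regular triangles, squares and hexagons fit together, and regular pentagons do not. The illustration suggests much more than the theorem contains. A symmetry of a tile need not preserve the tiling, nor even the neighbors of that tile. Moreover, a tiling by congruent tiles need not be periodic, and some tiles admit no periodic tiling at all~\cite{SMKG}. So the classical restriction says nothing about the symmetry of the tile itself.

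In 1982, Danzer, Gr\"unbaum \& Shephard~\cite{DGS} asked whether all tiles of a plane tiling can have five-fold symmetry. The tiles are closed topological discs, and some condition on their sizes is needed to make the question interesting. Its basic form concerns \emph{monohedral} tilings, in which all tiles are congruent.

\begin{problem}
Can the plane be tiled by congruent copies of a closed topological disc which has five-fold rotational symmetry?
\end{problem}

The purpose of this paper is to show that the answer is no, and that the same holds for every order $n\geq 7$. Thus \emph{the symmetry group of the tile of a monohedral tiling is one of the ten crystallographic point groups of the plane} (Theorem~\ref{thm:main}). The tiling may contain mirror images of the tile. The boundary of the tile is an arbitrary Jordan curve; it may have no tangents and infinite length.

The obstruction is local. A disc of diameter $D$ and area $a$ with a forbidden rotation can be surrounded by at most $O(\log(4D^2/a))$ layers of its copies (Corollary~\ref{cor:heesch}). We also exclude two classes of tilings whose tiles are not congruent, namely those by discs of equal perimeter and those by similar polygons (Theorems~\ref{thm:perimeter} and~\ref{thm:similar}). For tiles of bounded size and otherwise unrelated shapes, the question of \cite{DGS} is not settled here.

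Our approach has a parallel in the local theory of Delone sets, and specifically in the paper of Dolbilin, Garber, Leopold \& Schulte~\cite{DGLS} on the regularity radius in $\R^3$. Its starting point is an argument of Shtogrin~\cite{Sto}, which plays the local rotations at neighboring points against each other and rules out all orders $n\geq 7$. The critical cases that remain are then examined one by one, and a bound on towers of subgroups turns the restriction on local groups into a criterion for regularity. We use this last step for tiles in Corollary~\ref{cor:four}. Where Shtogrin's argument has a common shortest distance, ours has a common \emph{period}: the rotation of each tile moves every boundary point along the boundary by the same length. A point can therefore be handed from the rotation of one tile to the rotation of the next. If the common edges are too long, the point comes back in a way that the product of these rotations does not allow.

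Section~\ref{hist} describes earlier work. Section~\ref{basics} collects the facts on tilings that we need, and introduces a notion of length which applies to all arcs. In Section~\ref{local} we bound the lengths of edges, which is enough for $n\geq 7$. Section~\ref{five} treats the order $5$. The main results are derived in Section~\ref{main}, and the length function is constructed in Appendix~\ref{appendix}.

\section{History and status of the problem}
\label{hist}

Tilings by shapes with five-fold symmetry have been sought since D\"urer and Kepler. Their well-known patterns contain rhombi or fused decagons, which lack this symmetry. We refer to \cite{DGS,GS,Kap} for the history, and summarize the relevant results under three headings.

{\it Tiles of unrestricted size.}\ If tiles may be arbitrarily large, then all tiles of a tiling can have five-fold symmetry; see \cite{DGS,Kap}.

{\it Convex tiles.}\ A convex tile of a monohedral tiling is a polygon with at most six sides (see \cite{Niv,GS}). It therefore has no rotation of order $n\geq 7$. With a rotation of order $5$ it would be a regular pentagon, which does not tile. This argument does not extend to non-convex tiles, whose boundaries can interlock in arbitrarily complicated ways.

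{\it Local groups of Delone sets.}\ Let $X$ be a Delone set with covering radius $R$. The local group at $\bx\in X$ consists of the isometries which fix $\bx$ and preserve the set of points of $X$ within distance $2R$ of $\bx$. In $\R^3$, some point has a local group without rotations of order $n\geq 7$; this is Dolbilin's extension of Shtogrin's theorem \cite[Theorem~4.2]{DGLS}. In $\R^2$, Dolbilin \& Shtogrin~\cite{DSh} proved that the points with a crystallographic local group again form a Delone set. In these theorems the rotation preserves a whole neighborhood of its center. In our problem it preserves a single tile, and the neighbors may be arranged without any symmetry.

We know of no earlier solution of the Problem. Our proof borrows three standard ideas. First, the boundary of a tile with $n$-fold symmetry behaves like a relator $w^n$. Bounding the overlaps of such relators and then applying Euler's formula is the method of small cancellation theory (see \cite{LS}, and \cite{DH} for relators which are powers). Second, the count in Section~\ref{five} is a discharging argument. Third, our length function is made from covering numbers, as in Haar's construction of an invariant measure~\cite{Haar}.

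\section{Tilings, coronas, and lengths of arcs}
\label{basics}

Points of $\R^2$ are written in bold. A \emph{disc} is a subset of $\R^2$ homeomorphic to the closed unit disc, and an \emph{arc} is a subset homeomorphic to $[0,1]$. By the area of a disc we mean the area of its interior. The boundary of a disc is a Jordan curve, and we always give it the positive (counterclockwise) orientation. A disc has \emph{$n$-fold symmetry} if some rotation by $2\pi/n$ maps it onto itself.

\begin{definition}
A \emph{packing} is a locally finite family $\cT$ of discs, called \emph{tiles}, with mutually disjoint interiors. It is a \emph{tiling} if the tiles cover $\R^2$. A tile is \emph{surrounded} if it lies in the interior of the union of all tiles. A \emph{vertex} is a point which lies in at least three tiles, and its \emph{degree} $\deg\bv$ is the number of these tiles. A vertex is \emph{inner} if all tiles containing it are surrounded.
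\end{definition}

Local finiteness is automatic if the diameters of the tiles are bounded above and their areas are bounded below by a positive number, and so in particular for congruent tiles. In a tiling, all tiles are surrounded and all vertices are inner.

For $\cP\subseteq\cT$, let $\cP^+$ be the set of all tiles which meet a tile of $\cP$, and let $V(\cP)$ be the set of vertices lying on tiles of $\cP$. The \emph{coronas} of a tile $T$ are the sets
\[ \cK_0(T):=\{T\},\qquad \cK_{k+1}(T):=\cK_k(T)^+ .\]
Suppose all tiles have diameter at most $D$ and area at least $a$. Then the tiles of $\cK_k(T)$ lie in a circle of radius $(k+1)D$, and hence
\begin{equation}
\label{growth}
|\cK_k(T)|\leq \pi (k+1)^2D^2/a .
\end{equation}

The next two lemmas are standard for tilings (compare \cite[Chapter~3]{GS}). We give the proofs, since we use them for packings and allow two tiles to have a disconnected intersection.

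\begin{lemma}
\label{lem:euler}
If $\cP$ is a finite set of tiles of a packing, then $V(\cP)$ is finite and
\begin{equation}
\label{euler}
\sum_{\bv\in V(\cP)}(\deg\bv-2)\,\leq\, 2\,|\cP^+| .
\end{equation}
\end{lemma}

\begin{proof}
A point which lies in two tiles lies on the boundary of both. Given a finite set of vertices, join an interior point of each tile to those of the given vertices which lie on its boundary, using the images of radii of the unit disc. This is a plane drawing of the bipartite incidence graph of tiles and vertices. As $K_{3,3}$ is not planar, three tiles have at most two points in common. By local finiteness, $V(\cP)$ and $\cP^+$ are therefore finite. A simple planar bipartite graph has at most twice as many edges as nodes. For the incidence graph of $V(\cP)$ and $\cP^+$ this reads $\sum\deg\bv\leq 2|V(\cP)|+2|\cP^+|$.
\end{proof}

\begin{lemma}
\label{lem:edges}
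A surrounded tile $A$ has at least two vertices. They divide $\partial A$ into arcs, each of which lies on the boundary of exactly one other tile.
\end{lemma}

\begin{proof}
Each point of $\partial A$ is a limit of points covered by other tiles, so it lies in another tile. If it is not a vertex, this tile is unique. Hence the non-vertices of $\partial A$ are partitioned into finitely many relatively closed sets, one for each tile $B\neq A$ that occurs. So each component of the set of non-vertices lies in a single curve $\partial B$. If $A$ had at most one vertex, we would get $\partial A\subseteq\partial B$, hence $\partial A=\partial B$ and $A=B$, which is absurd.
\end{proof}

The arcs of Lemma~\ref{lem:edges} are the \emph{edges} of $A$. The two tiles along an edge lie on opposite sides of it, so their boundaries traverse it in opposite directions. If both tiles are surrounded, it is an edge of both. Exactly $\deg\bv$ edges end at an inner vertex $\bv$, since each tile at $\bv$ contains two of them and each of them lies in two tiles.

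We need to compare the lengths of edges. Ordinary length may be infinite, and a Hausdorff measure which is finite on $\partial A$ may vanish on some of its subarcs. We therefore let lengths take values in a larger ordered space.

\begin{definition}
\label{def:length}
A \emph{length function} for a family of discs assigns to every arc $\gamma$ on the boundary of one of the discs an element $\ell(\gamma)$ of a totally ordered real vector space $\Lambda$, such that:\\
(1) $\ell(\gamma)>0$;\\
(2) $\ell(\gamma)=\ell(\gamma')+\ell(\gamma'')$ if an interior point cuts $\gamma$ into $\gamma'$ and $\gamma''$;\\
(3) congruent arcs have the same length.
\end{definition}

A single point is given length $0$. The \emph{perimeter} of a disc is the sum of the lengths of the arcs in a subdivision of its boundary. By (2) it does not depend on the subdivision, and by (3) congruent discs have the same perimeter. If all boundaries are rectifiable, ordinary length is a length function with $\Lambda=\R$. In general we have the following result, which is proved in Appendix~\ref{appendix}.

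\begin{theorem}
\label{thm:length}
Every family of discs has a length function.
\end{theorem}

The positive arcs of $\partial T$ that start at a given point are nested. By (1) and (2), such an arc is determined by its length, and the shorter of two such arcs is contained in the longer one. We will not assume that every intermediate value occurs as a length.

\section{Local conditions at edges and vertices}
\label{local}

In this section and the next, $n\geq 3$ and $\cT$ is a packing in which every tile has $n$-fold symmetry. We assume that all tiles have the same perimeter with respect to some length function $\ell$. We write this perimeter as $np$ and call $p$ the \emph{period}. For a tile $T$, let $\rho_T$ be the counterclockwise rotation by $2\pi/n$ which preserves $T$. Recall that a product of $k$ such rotations, with arbitrary centers, is a rotation by $2\pi k/n$ whenever $n$ does not divide $k$.

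\begin{lemma}
\label{lem:shift}
For every tile $T$ and every $\bx\in\partial T$, the positive arc of $\partial T$ from $\bx$ to $\rho_T(\bx)$ has length $p$.
\end{lemma}

\begin{proof}
By Brouwer's theorem, the center $\bc$ of $\rho_T$ lies in $T$. It does not lie on $\partial T$. Otherwise $\rho_T$ would act on the open arc $\partial T\setminus\{\bc\}$ as an increasing homeomorphism of finite order, and hence as the identity.

The orbit of $\bx$ thus consists of $n$ points, which cut $\partial T$ into $n$ arcs. Let $\sigma$ be the power of $\rho_T$ which takes $\bx$ to the next point of the orbit in the positive direction. Since $\sigma$ preserves the cyclic order on $\partial T$, it permutes the $n$ arcs cyclically. So each of them has length $p$, and the polar angle about $\bc$ changes by the same amount along each of them. The total change is $2\pi$, because $\partial T$ winds once around $\bc$. Hence $\sigma$ is the rotation by $2\pi/n$, that is, $\sigma=\rho_T$.
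\end{proof}

We now let the rotations of two adjacent tiles act on the same points.

\begin{theorem}[Edge Bound]
\label{thm:edge}
Every edge has length at most $p$. In particular, every surrounded tile has at least $n$ edges and at least $n$ vertices.
\end{theorem}

\begin{proof}
Let the edge $e$ lie on the tiles $A$ and $B$, and let $\partial A$ traverse it from $\bu$ to $\bv$. Suppose $\ell(e)>p$. By Lemma~\ref{lem:shift}, the point $\rho_A(\bu)$ lies on $e$ and differs from $\bv$. Let $\by$ be any point of $e$ between $\rho_A(\bu)$ and $\bv$. The part of $e$ from $\bu$ to $\by$ has length at least $p$, so $\bx:=\rho_A^{-1}(\by)$ lies on $e$, and the part of $e$ between $\bx$ and $\by$ has length $p$. The boundary of $B$ traverses this part from $\by$ to $\bx$, and so $\rho_B(\by)=\bx$.

Thus $\rho_A\rho_B$ has infinitely many fixed points $\by$. This is impossible, since $\rho_A\rho_B$ is a rotation by $4\pi/n$ and $n\geq 3$.
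\end{proof}

\begin{corollary}
\label{cor:seven}
Let $n\geq 7$, and let $\cP$ be a finite set of surrounded tiles. Then $|\cP^+|\geq\frac76|\cP|$.
\end{corollary}

\begin{proof}
We have $\deg\bv\leq 3(\deg\bv-2)$ for every vertex. Theorem~\ref{thm:edge} and \eqref{euler} therefore give $7|\cP|\leq\sum_{\bv\in V(\cP)}\deg\bv\leq 6|\cP^+|$.
\end{proof}

For $n=5$ we must also consider three tiles at a time. Let $\bv$ be an inner vertex of degree~$3$. Label its edges $e_0,e_1,e_2$ and its tiles $T_0,T_1,T_2$, with indices modulo $3$, so that $\partial T_i$ arrives at $\bv$ along $e_i$ and leaves along $e_{i+1}$. Put $\rho_i:=\rho_{T_i}$. If $e_i$ has a point such that the part of $e_i$ between $\bv$ and this point has length $s$, we denote the point by $e_i(s)$. In particular, $e_i(0)=\bv$.

\begin{lemma}
\label{lem:transfer}
Suppose $e_i(s)$ exists and $p-s\leq\ell(e_{i+1})$. Then $e_{i+1}(p-s)$ exists, and
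\[ \rho_i\big(e_i(s)\big)=e_{i+1}(p-s). \]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:edge}, $s\leq p$. The positive arc of $\partial T_i$ from $e_i(s)$ to its image under $\rho_i$ has length $p$, so it contains $\bv$. Its part after $\bv$ has length $p-s\leq\ell(e_{i+1})$, and therefore ends on $e_{i+1}$.
\end{proof}

\section{The group $C_5$}
\label{five}

Throughout this section, $n=5$. Our goal is an analogue of Corollary~\ref{cor:seven}. Euler's formula allows six edges per tile on average, so the Edge Bound alone is too weak. We first show that every vertex of degree $3$ has a short edge. This turns out to match Euler's formula exactly, and we then have to eliminate the case of equality.

\begin{lemma}
\label{lem:short}
At an inner vertex of degree $3$, some edge has length at most $p/2$.
\end{lemma}

\begin{proof}
We may assume that $e_0$ is a shortest edge at the vertex. Set $t:=\ell(e_0)$, and suppose $t>p/2$. Then both $t$ and $p-t$ are at most $\ell(e_i)$ for every $i$. Starting from the endpoint $e_0(t)$ of $e_0$, Lemma~\ref{lem:transfer} can be applied six times:
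\[
e_0(t)\xrightarrow{\rho_0}e_1(p-t)\xrightarrow{\rho_1}e_2(t)\xrightarrow{\rho_2}e_0(p-t)
\xrightarrow{\rho_0}e_1(t)\xrightarrow{\rho_1}e_2(p-t)\xrightarrow{\rho_2}e_0(t).
\]
So $\rho_2\rho_1\rho_0$ interchanges the two distinct points $e_0(t)$ and $e_0(p-t)$. But a rotation which interchanges two points is a half-turn, whereas $\rho_2\rho_1\rho_0$ is a rotation by $6\pi/5$.
\end{proof}

\begin{definition}
An inner vertex of degree $3$ is \emph{critical} if its edges have lengths $p$, $p$ and $p/2$. The tile which contains both edges of length $p$ is the \emph{main tile} of the vertex. A surrounded tile is \emph{perfect} if all its vertices are critical.
\end{definition}

\begin{remark}
Critical vertices exist. Take a five-pointed star with unit sides whose angles are alternately $72^\circ$ and $216^\circ$, and fit regular decagons with unit sides into its notches. All these tiles have period $2$. At each tip of the star, two decagons meet along a side of length~$1$.
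\end{remark}

\begin{lemma}
\label{lem:main}
If both endpoints of an edge $e$ of length $p$ are critical, then they have the same main tile.
\end{lemma}

\begin{proof}
Let $\bv$ be a critical vertex, labeled so that $\ell(e_0)=\ell(e_1)=p$ and $\ell(e_2)=p/2$. Its main tile is $T_0$. Lemma~\ref{lem:transfer} gives
\[
e_2(p/2)\xrightarrow{\rho_2}e_0(p/2)\xrightarrow{\rho_0}e_1(p/2)\xrightarrow{\rho_1}e_2(p/2).
\]
In particular, the midpoints $e_0(p/2)$ and $e_1(p/2)$ exist, and $\tau_0:=\rho_2\rho_1\rho_0$ and $\tau_1:=\rho_0\rho_2\rho_1$ are the counterclockwise rotations by $6\pi/5$ about these two points. The same lemma gives
\[
\bv\xrightarrow{\rho_0}e_1(p)\xrightarrow{\rho_1}\bv\xrightarrow{\rho_2}e_0(p)\xrightarrow{\rho_0}\bv ,
\]
so that $\tau_0(\bv)=e_0(p)$ and $\tau_1(e_1(p))=\bv$. Now $\partial T_0$ traverses $e_0$ from $e_0(p)$ to $\bv$, and $e_1$ from $\bv$ to $e_1(p)$. Hence the following holds for both edges of length $p$ at $\bv$. \emph{If the edge is oriented by the main tile of $\bv$, then the counterclockwise rotation by $6\pi/5$ about its midpoint takes its last point to its first point.}

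Apply this at both endpoints of $e$. If the main tiles were different, they would give $e$ opposite orientations. The rotation by $6\pi/5$ about the midpoint of $e$ would then interchange the endpoints of $e$, which is impossible.
\end{proof}

\begin{lemma}
\label{lem:perfect}
A perfect tile has exactly five edges, all of length $p$. Two perfect tiles have no common edge.
\end{lemma}

\begin{proof}
Let $T$ be perfect. Each of its edges has length $p$ or $p/2$, and no two consecutive edges have length $p/2$. If the two lengths alternated around $\partial T$, then $5p$ would be an integer multiple of $3p/2$, which it is not. So $T$ has two consecutive edges of length $p$, and it is the main tile of their common vertex. By Lemma~\ref{lem:main} it is also the main tile of the next vertex, and so on around $\partial T$. Hence all edges of $T$ have length $p$, and there are five of them.

If two perfect tiles had a common edge, both would be the main tile of an endpoint of this edge. However, a critical vertex has only one main tile.
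\end{proof}

\begin{theorem}
\label{thm:five}
Let $n=5$, and let $\cP$ be a finite set of tiles such that all tiles of $\cP^+$ are surrounded. Then $|\cP^+|\geq\frac{222}{221}|\cP|$.
\end{theorem}

\begin{proof}
Put $b:=|\cP^+\setminus\cP|$. We must show that $|\cP|\leq 221\,b$. Note that all vertices in $V(\cP)$ are inner.

Give an edge $e$ the weight $w(e):=1$ if $\ell(e)>p/2$, and $w(e):=\frac12$ otherwise. Then $\ell(e)\leq w(e)p$ by the Edge Bound. For a surrounded tile $T$, let $W(T)$ be the sum of the weights of its edges. As $T$ has perimeter $5p$, we get $W(T)\geq 5$. If $T$ has an edge whose length is neither $p$ nor $p/2$, then this inequality is strict, and so $W(T)\geq\frac{11}{2}$.

If the edges $e,e'$ of $T$ meet at $\bv$, set
\[ c(T,\bv):=\frac{w(e)+w(e')}{W(T)} .\]
For fixed $T$, these numbers add up to $2$. For $\bv\in V(\cP)$ define
\[ \delta(\bv):=\deg\bv-2-\sum_{T\ni\bv}c(T,\bv)\;\geq\;\deg\bv-2-\frac25\sum_{e\ni\bv}w(e). \]
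We claim that $\delta(\bv)\geq 0$ always, and that $\delta(\bv)\geq\frac{1}{55}\deg\bv$ unless $\bv$ is critical. By Lemma~\ref{lem:short} there are three cases.
\vskip.03in

\noindent
{\bf Case 1.}\ {\it The degree $d$ of $\bv$ is at least $4$.} Then $\delta(\bv)\geq\frac35d-2\geq\frac1{10}d$.
\vskip.03in

\noindent
{\bf Case 2.}\ {\it The degree is $3$, and at least two edges have weight $\frac12$.} Then $\delta(\bv)\geq 1-\frac45>\frac3{55}$.
\vskip.03in

\noindent
{\bf Case 3.}\ {\it The degree is $3$, and the weights are $1,1,\frac12$.} Then $\delta(\bv)\geq 0$. If $\bv$ is not critical, one of its edges has a length other than $p$ and $p/2$. For both tiles $T$ along this edge, $W(T)\geq\frac{11}2$, and the numerator of $c(T,\bv)$ is at least $\frac32$. The estimate therefore improves to
\[ \delta(\bv)\geq 2\cdot\tfrac32\left(\tfrac15-\tfrac2{11}\right)=\tfrac3{55}. \]
This proves the claim.
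\vskip.03in

Every tile of $\cP$ has all its vertices in $V(\cP)$. Hence \eqref{euler} gives
\[ \sum_{\bv\in V(\cP)}\delta(\bv)\leq 2|\cP^+|-2|\cP|=2b. \]
Let $q$ be the number of tiles of $\cP$ which are not perfect. Each of them has a non-critical vertex, so $q$ is at most the sum of the degrees of the non-critical vertices in $V(\cP)$. By the claim, $q\leq 110\,b$.

It remains to count the perfect tiles of $\cP$. By Lemma~\ref{lem:perfect}, each has five edges of length $p$. The tile on the other side of such an edge is one of the $q$ non-perfect tiles of $\cP$, or one of the $b$ tiles of $\cP^+\setminus\cP$. No tile has more than five edges of length $p$, so $\cP$ contains at most $q+b$ perfect tiles. Altogether, $|\cP|\leq 2q+b\leq 221\,b$.
\end{proof}

\section{The crystallographic restriction for tiles}
\label{main}

The results of the last two sections force the coronas of a tile to grow exponentially. In the Euclidean plane this cannot continue for long.

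\begin{theorem}
\label{thm:coronas}
Let $n=5$ or $n\geq 7$. Consider a packing by discs with $n$-fold symmetry which have diameter at most $D$, area at least $a>0$, and the same perimeter with respect to some length function. If $T$ is a tile and all tiles of $\cK_k(T)$ are surrounded, then
\begin{equation}
\label{final}
\left(\frac{222}{221}\right)^{k}\leq\pi(k+1)^2\,\frac{D^2}{a}.
\end{equation}
In particular, the packing is not a tiling.
\end{theorem}

\begin{proof}
For $0\leq j<k$, all tiles of $\cK_j(T)^+=\cK_{j+1}(T)$ are surrounded. Corollary~\ref{cor:seven} or Theorem~\ref{thm:five} gives $|\cK_{j+1}(T)|\geq\frac{222}{221}|\cK_j(T)|$, and \eqref{final} follows from \eqref{growth}. In a tiling, \eqref{final} would hold for all $k$, which is impossible.
\end{proof}

We can now answer the Problem. As usual, $C_n$ is the group generated by a plane rotation of order $n$, and $D_n$ is its extension by a reflection.

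\begin{theorem}
\label{thm:main}
If congruent copies of a disc $P$ tile $\R^2$, then the symmetry group of $P$ is $C_n$ or $D_n$ with $n\in\{1,2,3,4,6\}$. In particular, $P$ does not have five-fold symmetry. All ten groups occur.
\end{theorem}

\begin{proof}
The symmetry group of $P$ is compact and fixes a point, so it is $C_n$ or $D_n$ for some $n$, or else it contains all rotations about that point. If it is not one of the ten groups listed, then $P$ has $n$-fold symmetry with $n=5$ or with some $n\geq 7$. The same is then true of every congruent copy of $P$, direct or mirrored. By Theorem~\ref{thm:length} the tiles have a length function, and being congruent they have the same perimeter. This contradicts Theorem~\ref{thm:coronas}.

A scalene triangle, a generic parallelogram, a non-regular isosceles triangle and a non-square rectangle tile the plane, and have the groups $C_1$, $C_2$, $D_1$ and $D_2$. The three regular tilings give $D_3$, $D_4$ and $D_6$. Replacing every edge of a regular tiling by a directly congruent copy of one shallow, centrally symmetric S-shaped arc gives $C_3$, $C_4$ and $C_6$.
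\end{proof}

The \emph{Heesch number} of a disc $P$ measures how many times $P$ can be completely surrounded by congruent copies (see \cite{Mann}). If it exceeds $k$, there is a packing by copies of $P$ in which all tiles of $\cK_k(P)$ are surrounded. Since $\pi D^2/a\geq 4$ by the isodiametric inequality, \eqref{final} has the following consequence.

\begin{corollary}
\label{cor:heesch}
There is an absolute constant $c$ such that every disc of diameter $D$ and area $a$ with $n$-fold symmetry, where $n=5$ or $n\geq 7$, has Heesch number at most $c\log(4D^2/a)$.
\end{corollary}

Next we turn to tiles which are not congruent. A rectifiable Jordan curve of length $L$ has diameter at most $L/2$, so Theorem~\ref{thm:coronas} with ordinary length gives the following.

\begin{theorem}
\label{thm:perimeter}
Let $n=5$ or $n\geq 7$. There is no tiling of $\R^2$ by discs with $n$-fold symmetry whose boundaries all have the same finite length and whose areas are bounded below by a positive number.
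\end{theorem}

For polygons we can count angles instead of lengths, and then the tiles may have different sizes.

\begin{theorem}
\label{thm:similar}
Let $n=5$ or $n\geq 7$. There is no tiling of $\R^2$ by mutually similar polygonal discs with $n$-fold symmetry whose diameters lie between two positive bounds.
\end{theorem}

\begin{proof}
Suppose there is such a tiling, and let each tile have $N$ corners. For $0<\theta<2\pi$, let $f(\theta)$ be the number of corners of a tile with interior angle $\theta$, minus the number with interior angle $2\pi-\theta$. The rotations of a tile permute its corners freely, so $f(\theta)$ is a multiple of $n$. The exterior angles add up to $2\pi$, that is,
\begin{equation}
\label{turn}
\sum_{\theta<\pi}f(\theta)(\pi-\theta)=2\pi .
\end{equation}
Hence $m:=\sum_{\theta<\pi}|f(\theta)|$ is a positive multiple of $n$.

If a tile $T$ has interior angle $\theta$ at $\bx\in\partial T$, put $\varphi(T,\bx):=\sgn f(\theta)$. This is $0$ unless $\bx$ is a corner of $T$, and its sum over the corners of $T$ is $m$. Let $\Phi(\bx):=\sum_{T\ni\bx}\varphi(T,\bx)$. If $\bx$ lies in exactly two tiles, their angles add up to $2\pi$, and so $\Phi(\bx)=0$. We claim that there is an integer $h>0$ with $2h<m$ such that $\Phi(\bv)\leq h(\deg\bv-2)$ for all vertices $\bv$.
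\vskip.03in

\noindent
{\bf Case 1.}\ $m\geq 7$. Since $\Phi(\bv)\leq\deg\bv$, we can take $h=3$.
\vskip.03in

\noindent
{\bf Case 2.}\ $m=n=5$. Then $f(\theta)\neq0$ for only one $\theta<\pi$, and \eqref{turn} gives $\theta=3\pi/5$ and $f(\theta)=5$. So $\varphi$ is positive only at angles $3\pi/5$. At most three such angles fit around a point, and at most two if the point has degree $3$. Thus we can take $h=2$.
\vskip.03in

Now let $\cP$ be a finite set of tiles, and let $b:=|\cP^+\setminus\cP|$. Add up $\Phi(\bx)$ over all points $\bx$ which are corners of tiles of $\cP$. Each tile of $\cP$ contributes $m$, and each tile of $\cP^+\setminus\cP$ contributes at least $-N$. By the claim and \eqref{euler},
\[ m|\cP|-Nb\leq 2h(|\cP|+b), \]
and therefore $|\cP|\leq(N+2h)b$. So the coronas of a tile grow exponentially, contrary to \eqref{growth}.
\end{proof}

Finally, as in \cite{DGLS}, a restriction on the local groups yields a uniform local criterion for regularity. The $k$-coronas of two tiles $T,T'$ are \emph{equivalent} if some isometry maps $T$ to $T'$ and $\cK_k(T)$ onto $\cK_k(T')$. A tiling is \emph{isohedral} if its symmetry group is transitive on the tiles. For edge-to-edge tilings by polygons, equivalence of the first coronas implies isohedrality~\cite{SD}. For arbitrary discs, the tower argument of \cite{DDSG,DS} needs a number of coronas that depends on the symmetry group of the tile. Theorem~\ref{thm:main} removes this dependence. We include the short argument for completeness.

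\begin{corollary}
\label{cor:four}
A tiling of $\R^2$ by discs with mutually equivalent $4$-coronas is isohedral.
\end{corollary}

\begin{proof}
Let $S_j(T)$ be the group of isometries which preserve both $T$ and $\cK_j(T)$. The tiling is monohedral, so $|S_0(T)|\in\{1,2,3,4,6,8,12\}$ by Theorem~\ref{thm:main}. Each of these numbers is a product of at most three primes. Hence the tower $S_0(T)\supseteq\dots\supseteq S_4(T)$ has a step with $S_{j-1}(T)=S_j(T)$, and the same $j$ works for all tiles. It follows that every equivalence between two $(j-1)$-coronas is also an equivalence between the $j$-coronas.

Let $g$ be an equivalence between the $j$-coronas of $T$ and $T'$, and let the tile $U$ meet $T$. Since $\cK_{j-1}(U)\subseteq\cK_j(T)$, the isometry $g$ maps $\cK_{j-1}(U)$ into $\cK_{j-1}(g(U))$. Both sets have the same number of tiles, so it maps one onto the other. Thus $g$ is an equivalence between the $j$-coronas of $U$ and $g(U)$. Any two tiles are joined by a chain of tiles in which consecutive ones meet. By induction along such chains, $g$ maps every tile to a tile. So $g$ is a symmetry of the tiling which takes $T$ to $T'$.
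\end{proof}

\section{Concluding remarks}

Table~\ref{tab:groups} lists the possible symmetry groups of the tile of a monohedral tiling. It also shows the number of coronas that the proof of Corollary~\ref{cor:four} requires for each group. We do not claim that these numbers are the smallest possible.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Group of the tile & Order & Occurs & Sufficient coronas\\ \hline
$C_1$ & $1$ & Yes & $1$\\ \hline
$C_2$, $D_1$, $C_3$ & $2$, $2$, $3$ & Yes & $2$\\ \hline
$C_4$, $D_2$, $C_6$, $D_3$ & $4$, $4$, $6$, $6$ & Yes & $3$\\ \hline
$D_4$, $D_6$ & $8$, $12$ & Yes & $4$\\ \hline
$C_5$, $D_5$ & $5$, $10$ & No (Theorem~\ref{thm:five}) & --\\ \hline
$C_n$, $D_n$ with $n\geq 7$ & $n$, $2n$ & No (Corollary~\ref{cor:seven}) & --\\ \hline
\end{tabular}
\end{center}
\caption{Symmetry groups of tiles in monohedral tilings of the plane.}
\label{tab:groups}
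\end{table}

The question of \cite{DGS} remains open for tiles of bounded size which have different shapes, even if there are only finitely many shapes. Theorems~\ref{thm:perimeter} and~\ref{thm:similar} show that an example could consist neither of discs of equal finite perimeter nor of similar polygons. Our method breaks down because the Edge Bound fails when the periods differ. For instance, a regular pentagon fits into a notch of a pentagram with the same side length, and then shares two of its periods with it.

We also do not know whether the logarithm in Corollary~\ref{cor:heesch} is needed, that is, whether the Heesch numbers of discs with five-fold symmetry have an absolute upper bound.

\appendix

\section{Construction of a length function}
\label{appendix}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We define $\ell$ on all arcs of the plane at once. For an arc $\gamma$ and an integer $m\geq 1$, let $N_m(\gamma)$ be the smallest number of consecutive subarcs of diameter at most $1/m$ into which $\gamma$ can be divided. This number is finite by uniform continuity, and it is the same for congruent arcs. By the triangle inequality,
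\begin{equation}
\label{pos}
N_m(\gamma)\geq m\diam\gamma .
\end{equation}
If an interior point cuts $\gamma$ into $\gamma'$ and $\gamma''$, then
\begin{equation}
\label{add}
N_m(\gamma)\leq N_m(\gamma')+N_m(\gamma'')\leq N_m(\gamma)+1 .
\end{equation}
Indeed, subdivisions of $\gamma'$ and $\gamma''$ combine to a subdivision of $\gamma$. Conversely, adding the cut point to a subdivision of $\gamma$ creates at most one more subarc.

Fix a non-principal ultrafilter on the positive integers. Along it, every real sequence has a limit in $[-\infty,+\infty]$. Let $\Lambda$ be the vector space of all real sequences modulo the subspace of sequences with a finite limit. Call an element of $\Lambda$ positive if its representatives have limit $+\infty$. Sums and positive multiples of positive elements are positive. For every $\lambda\in\Lambda$, exactly one of the following holds: $\lambda$ is positive, $\lambda=0$, or $-\lambda$ is positive. So $\Lambda$ is a totally ordered real vector space.

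Let $\ell(\gamma)\in\Lambda$ be the class of the sequence $(N_m(\gamma))_{m\geq1}$. Then $\ell(\gamma)>0$ by \eqref{pos}. Bounded sequences represent $0$, so $\ell$ is additive by \eqref{add}. Congruent arcs give the same sequence. Thus $\ell$ has the three properties of Definition~\ref{def:length}.
\end{proof}

\end{document}
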